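\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\calM{\mathcal{M}}
\def\sh{\mathsf{sh}}
\def\nz{\mathsf{nz}}
\def\bS{\mathbf{S}}
\def\bN{\mathbf{N}}
\def\bW{\mathbf{W}}
\def\bE{\mathbf{E}}
\def\bC{\mathbf{C}}
\newcommand{\inv}{^{-1}}

\title{Non-closing flats in square complexes, and the undecidability of hyperbolicity for automatic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a finite non-positively curved square complex whose fundamental group is not hyperbolic and does not contain $\Z^2$. This gives a negative answer to Gromov's flat closing problem for cube complexes, already in dimension 2, and to the question whether a biautomatic group without $\Z^2$ must be hyperbolic.

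The construction can simulate any Turing machine. It follows that no algorithm decides whether an automatic group is hyperbolic, even when an automatic structure is given, and that no algorithm decides from its Stallings graph whether a quasi-convex subgroup of an automatic group has finite height.
\end{abstract}

\section{Introduction}

A good part of the algorithmic theory of hyperbolic groups depends only on their being automatic. Kharlampovich, Miasnikov and Weil \cite{KMW} showed that, in an automatic group with language of representatives $L$, every $L$-quasi-convex subgroup has a finite and computable Stallings graph, and they used this graph to decide membership and to compute intersections. For problems about conjugates, such as computing the height of a subgroup, they need an additional packing hypothesis, which they verify for hyperbolic groups. One would therefore like to know what separates an automatic group from a hyperbolic one, and whether the difference can be detected from the automatic structure.

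These are old questions. The list \cite{BMS} asks whether one can decide if an automatic group is hyperbolic, and whether every biautomatic group with no subgroup isomorphic to $\Z^2$ is hyperbolic. The second question has a geometric counterpart, Gromov's \emph{flat closing problem} \cite{Gromov}: if the universal cover of a compact non-positively curved space contains a flat plane, must the fundamental group contain $\Z^2$? The two meet in the class of non-positively curved square complexes, whose fundamental groups are biautomatic \cite{GS,NR}.

The purpose of this paper is to answer these questions negatively within that class. Our main result, Theorem~\ref{thm: main}, effectively associates with each Turing machine a finite non-positively curved square complex. Its fundamental group is hyperbolic if the machine accepts, and contains $\Z^2$ if the machine rejects. If the machine runs forever, the group is not hyperbolic and does not contain $\Z^2$.

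In Section~\ref{sec: applications}, we deduce that hyperbolicity, the existence of a $\Z^2$ subgroup and virtual specialness are undecidable for these complexes. We also show that finiteness of the height is undecidable for $L$-quasi-convex subgroups of biautomatic groups. Thus the computation of the height in \cite{KMW} cannot be extended to all automatic groups.

The connection between flat closing and tilings was studied by Wise \cite{Wise} and by Kari and Papasoglu \cite{KP}. A set of Wang tiles defines a square complex, which is non-positively curved exactly if the tile set is \emph{4-way deterministic}. Kari and Papasoglu constructed an aperiodic tile set with this property, and Lukkarila \cite{Lukkarila} extended Berger's undecidability theorem \cite{Berger} to such tile sets. These results do not settle the group-theoretic questions, because a flat in the complex may use mirror images of the tiles. Such a flat is not a tiling, and it can be periodic even though no tiling is. Controlling these flats is the main task of this paper.

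In higher dimension, Italiano, Martelli and Migliorini \cite{IMM} found a group of type F which is not hyperbolic and has no Baumslag--Solitar subgroup, and Martelli \cite{Martelli} announced a counterexample to flat closing for general compact locally CAT(0) spaces. Both examples come from a fibered hyperbolic 5-manifold and have dimension 4. To our knowledge, no cubical, automatic or 2-dimensional example was known.

Our proof uses a sequence of tile sets, each of which simulates the next. This idea is taken from the fixed-point tile sets of Durand, Romashchenko and Shen \cite{DRS}. Reversible versions were developed by Guillon and Zinoviadis \cite{Zinoviadis}, and the way we create and erase intermediate values goes back to Bennett \cite{Bennett}. The new ingredient is a \emph{thinning} procedure (Section~\ref{sec: thinning}). It reduces the number of values stored in a tile to an absolute constant, and it creates no new flat, with or without mirror images.

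The paper is organized as follows. Section~\ref{sec: complexes} translates the problem into the language of tiles. Section~\ref{sec: family} states the main theorem and defines a sequence of tile sets depending on a table $\theta$. Section~\ref{sec: layouts} constructs a simulation of each of these tile sets, and thins it. In Section~\ref{sec: effective}, we choose $\theta$ so that the simulating tile set is the previous term of the sequence, and we complete the proof. The algorithmic consequences are given in Section~\ref{sec: applications}.

\section{Square complexes and tile sets}\label{sec: complexes}

\subsection{Deterministic tile sets}

A \emph{tile set} is a finite set $\tau$ of quadruples $t=(w,e,s,n)$. We view $t$ as a unit square whose west, east, south and north sides carry the \emph{colors} $w,e,s,n$. Colors of vertical sides are regarded as distinct from colors of horizontal sides. We say that $\tau$ is \emph{deterministic} if each tile is determined by the colors of any two adjacent sides.

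Let $X_\tau$ be the complex with one vertex, an oriented loop for each color, and a square with boundary $s\,e\,n\inv w\inv$ for each tile. We let $G_\tau=\pi_1(X_\tau)$. The link of the vertex is a bipartite graph, and it has no double edge exactly if $\tau$ is deterministic. In that case $X_\tau$ is non-positively curved and its universal cover $\tilde X_\tau$ is CAT(0). We refer to \cite{BH} for the standard facts on these spaces.

\subsection{Flats}

\begin{definition}
A \emph{flat} of $\tau$ consists of a map $t\colon\Z^2\to\tau$, a sign for each column and a sign for each row, subject to the following conditions. Draw each tile in its position, reflected left to right if its column is negative, and upside down if its row is negative. Then
\begin{itemize}
\item[(1)] adjacent tiles have the same color on their common side;
\item[(2)] adjacent tiles lying in columns (resp. rows) of opposite signs are distinct elements of $\tau$.
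\end{itemize}
The line between two adjacent columns or rows of opposite signs is called a \emph{mirror}. A \emph{tiling} is a flat in which all signs are positive. A flat is \emph{periodic} if its tiles and signs are invariant under translations by $(p,0)$ and $(0,p')$ for some $p,p'\ge1$. We then call $p$ a \emph{horizontal period}.
\end{definition}

Along a given vertical mirror, either all pairs of tiles touch by their east sides, or all touch by their west sides. We call the mirror \emph{eastern} or \emph{western} accordingly, and we define \emph{northern} and \emph{southern} mirrors in the same way.

\begin{lemma}\label{lm: flats}
Let $\tau$ be a deterministic tile set. Then $G_\tau$ is hyperbolic if and only if $\tau$ has no flat, and $G_\tau$ contains $\Z^2$ if and only if $\tau$ has a periodic flat.
\end{lemma}

\begin{proof}
Flats are the same thing as combinatorial maps from the square grid to $X_\tau$ which send horizontal edges to horizontal colors and are locally injective across edges. Such a map sends the link of each vertex to a closed path of length 4 without backtracking, hence to an embedded cycle. Since the link of $X_\tau$ has no shorter cycle, the map is a local isometry. It therefore lifts to an isometric embedding in $\tilde X_\tau$ \cite[II.4.14]{BH}. Conversely, an isometrically embedded plane in $\tilde X_\tau$ contains every square whose interior it meets, so it is a union of squares forming a grid, and it yields a flat.

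The first statement is now the Flat Plane Theorem \cite[III.H.1.5]{BH}: a group acting geometrically on a CAT(0) space is hyperbolic if and only if the space contains no isometrically embedded plane.

A periodic flat gives a local isometry from a torus to $X_\tau$, which is injective on $\pi_1$. Conversely, by the Flat Torus Theorem \cite[II.7.1]{BH}, a subgroup isomorphic to $\Z^2$ acts as a lattice of translations on an isometrically embedded plane. It preserves the grid, so the corresponding flat is periodic.
\end{proof}

\section{A programmable family of tile sets}\label{sec: family}

All Turing machines are started on the empty tape, in a non-halting state, and they halt by accepting or by rejecting. We prove the following result.

\begin{theorem}\label{thm: main}
There is an algorithm which, given a Turing machine $\calM$, outputs a deterministic tile set $\tau$ with the following properties.
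\begin{itemize}
\item[(1)] If $\calM$ accepts, then $\tau$ has no flat, and $G_\tau$ is hyperbolic.
\item[(2)] If $\calM$ rejects, then $\tau$ has a periodic tiling, and $G_\tau$ contains $\Z^2$.
\item[(3)] If $\calM$ does not halt, then $\tau$ has a tiling but no periodic flat. Hence $G_\tau$ is not hyperbolic and does not contain $\Z^2$.
\end{itemize}
\end{theorem}

Before we turn to the proof, we note the case of a machine that never halts.

\begin{cor}\label{cor: closing}
There is a finite non-positively curved square complex whose fundamental group is not hyperbolic and contains neither $\Z^2$ nor any other Baumslag--Solitar group. This group is torsion-free and biautomatic.
\end{cor}

\begin{proof}
Translation lengths show that a CAT(0) group can contain $BS(m,n)$ only if $|m|=|n|$, and $BS(m,\pm m)$ contains $\Z^2$. The group is torsion-free because the complex is aspherical, and it is biautomatic by \cite{GS,NR}.
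\end{proof}

The tile set in Theorem~\ref{thm: main} is the first term of a sequence $(\tau_k)_{k\ge0}$, which we now define. The colors of $\tau_k$ are tuples of strings of length $2^k$. All the $\tau_k$ are defined by the same formulas, and only the meaning of the operations changes with $k$.

\subsection{Strings, gates and circuits}\label{sec: gates}

The construction has three \emph{parameters}: a ring $\Sigma=\Z/q\Z$ with $q\ge4$, and two maps $\theta,\delta\colon\Sigma^2\to\Sigma$ with $\delta(0,0)=0$. They will be chosen in Section~\ref{sec: effective}.

Let $A_k$ be the set of strings of length $2^k$ over $\Sigma$. We identify each element of $\Sigma$ with the corresponding constant string. The operations $+,-,\times,\theta,\delta$ act on $A_k$ letter by letter. We use two more operations. The string $\sh(u,v)$ is obtained by deleting the first letter of $u$ and appending the first letter of $v$. The string $\nz(u)$ is $0$ if $u=0$, and $1$ otherwise.

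Cutting strings in half identifies $A_{k+1}$ with $A_k\times A_k$. We define $c_k\in A_k$ by
\begin{equation}\label{eq: c}
c_0=1,\qquad c_{k+1}=\big(\delta(0,\sh(0,c_k)),\ \delta(c_k,\sh(c_k,0))\big).
\end{equation}

A \emph{gate} is a formal expression of one of the following forms: an integer, the symbol $c$, $u$, $\nz(u)$, or $u\circ v$ with $\circ\in\{+,-,\times,\theta,\delta,\sh\}$, where $u$ and $v$ are variables. A \emph{circuit} consists of input variables, a finite sequence of further variables, each defined by a gate in the inputs and the earlier variables, and a list of variables designated as outputs. A circuit is a syntactic object and does not depend on the parameters. Once these are chosen, it can be evaluated in each $A_k$, with $c$ interpreted as $c_k$.

\begin{lemma}\label{lm: doubling}
With each circuit $\phi$, one can associate a circuit $\hat\phi$ with twice as many inputs and outputs, such that, for all parameters and all $k$, evaluating $\hat\phi$ in $A_k$ amounts to evaluating $\phi$ in $A_{k+1}=A_k\times A_k$.
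\end{lemma}

\begin{proof}
We proceed gate by gate. Integers and letter by letter operations act separately on the two halves, and $c$ is handled by \eqref{eq: c}. If $u=(u',u'')$ and $v=(v',v'')$, then $\sh(u,v)=(\sh(u',u''),\sh(u'',v'))$, and both halves of $\nz(u)$ are equal to $\nz(\nz(u')+\nz(u''))$.
\end{proof}

\subsection{The tile sets $\tau_k$}\label{sec: tau}

We let $K=46$. The colors of $\tau_k$ are tuples $z=(z_0,\dots,z_K)\in A_k^{K+1}$.

The \emph{monomials} in a finite set of variables are the expressions $1$, $c$, $u$, $\nz(u)$ and $u\circ v$ with $\circ\in\{\times,\theta,\delta,\sh\}$, where $u,v$ range over that set. A \emph{programmable expression} with \emph{control} $z_0$ is a sum
$$\sum_\mu\theta(\kappa_\mu,z_0)\times\mu,$$
taken over all these monomials, where the $\kappa_\mu$ are integers, called \emph{indices}. We give pairwise distinct indices, all at least 4, to all the terms of all the programmable expressions below. We always assume that $q$ exceeds these indices. The indices 2 and 3 are reserved: for $i\in\{2,3\}$, we require that $\theta(i,a)=1$ if $a=i$, and $\theta(i,a)=0$ otherwise. Let $\chi=1-\nz(\theta(3,c))$.

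We now fix five circuits, once and for all.
\begin{itemize}
\item The circuit $\phi_S$ has input $s=(s_0,\dots,s_K)$. Its outputs are $K+1$ programmable expressions in $s$ with control $s_0$, each multiplied by $\chi$.
\item The circuits $\phi_N$, $\phi_W$, $\phi_E$ are defined in the same way, with inputs $n$, $w$, $e$ and controls $n_0$, $w_0$, $e_0$, respectively.
\item The circuit $\psi$ has input $(w,e,s,n)$. Its outputs are $\theta(2,c)$, $\sh(s_0,s_0)-s_0$ and $4K+5$ programmable expressions in $(w,e,s,n)$ with control $s_0$, each multiplied by $\chi$.
\end{itemize}

\begin{definition}
The tile set $\tau_k$ consists of the quadruples $(w,e,s,n)$ of elements of $A_k^{K+1}$ such that
\begin{equation}\label{eq: tau}
e-w=\phi_S(s)=\phi_N(n),\qquad n-s=\phi_W(w)=\phi_E(e),\qquad \psi(w,e,s,n)=0 .
\end{equation}
We say that $k$ is \emph{live} if neither of the letters 2 and 3 occurs in $c_k$.
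\end{definition}

The following is immediate from \eqref{eq: tau}.

\begin{fact}\label{fact: tau}
Each $\tau_k$ is deterministic. If 3 occurs in $c_k$, then $\chi=0$ and $\tau_k$ consists of all the tiles $(w,w,s,s)$. If 2 occurs in $c_k$ and 3 does not, then $\tau_k$ is empty. If $k$ is live, then $\chi=1$ and $\theta(2,c_k)=0$.
\end{fact}

\section{Layouts}\label{sec: layouts}

In this section, we construct a tile set which simulates $\tau_{k+1}$ by $N\times N$ blocks, and whose tiles store at most 23 elements of $A_k$. The construction is described by a drawing on a torus, which depends neither on $k$ nor on the parameters.

\subsection{The tile set of a layout}\label{sec: layout tiles}

Let $\T=\R^2/\Z^2$, with fundamental square $[-\frac12,\frac12]^2$. All rectangles and segments are closed and parallel to the axes, and all coordinates are rational. A \emph{box} is a rectangle in the interior of the fundamental square. A \emph{horizontal band} is a set $\R/\Z\times J$, where $J$ is a closed interval in $(-\frac12,\frac12)$, and \emph{vertical bands} are defined symmetrically.

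\begin{definition}\label{def: layout}
A \emph{layout} $\Lambda$ consists of a finite set of variables and of the following data.
\begin{itemize}
\item[(a)] Each variable $v$ has a \emph{domain} $D_v$, which is a box or a band.
\item[(b)] Each band variable $x$ has a \emph{twist}. This is a segment joining the two sides of $D_x$, together with a box variable $f$ whose domain contains the segment in its interior. We say that the twist \emph{involves} $x$ and $f$.
\item[(c)] There are finitely many \emph{relations}, placed at distinct points which lie on no twist. A relation is an equation $v=\gamma$, where $\gamma$ is a gate. Each corner of each box $D_v$ carries a relation $v=\gamma$, and this corner is interior to the domains of the variables of $\gamma$. The other relations, called \emph{checks}, are placed at points interior to the domains of all their variables.
\item[(d)] Each variable $v$ has finitely many \emph{holes}. These are pairwise disjoint rectangles in the interior of $D_v$, which avoid all the twists and relations involving $v$.
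\end{itemize}
\end{definition}

An integer $N$ is \emph{fine} for $\Lambda$ if $1/8$ and all the coordinates occurring in $\Lambda$ are multiples of $3/N$. Given such an integer, we cut $\T$ into $N^2$ squares of side $1/N$, called \emph{sites}. A site \emph{knows} $v$ if it is contained in $D_v$ and in no hole of $v$. A variable is \emph{shared} across a side of a site if it is known on both sides. The \emph{load} of $\Lambda$ is the largest number of variables known at a site. It does not depend on $N$.

A relation at a corner of $D_v$ is assigned to the site of $D_v$ at that corner. A check is assigned to the site which has its point as south-west corner. Each site receives at most one relation, and it knows the variables of that relation.

\begin{definition}
A tile of $\tau_k(\Lambda)$ consists of a site $p$ and a map $\alpha$ from the variables known at $p$ to $A_k$, satisfying the relation assigned to $p$, if there is one. The color of a side records the position of this side in $\T$, and the value $\alpha(v)$ of each variable $v$ shared across it. There is one exception: if the east or north side of $p$ lies on the twist of $x$ by $f$, the value recorded for $x$ on that side is $\alpha(x)+\alpha(f)$.
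\end{definition}

Thus a variable keeps its value from a site to the next, except that $x$ increases by $f$ when we cross its twist eastwards or northwards. Since $N$ is fine, the variable $f$ is known at every site adjacent to the twist and at all the neighbors of such a site. In particular, two tiles at the same site have the same color on a side if and only if they agree on the variables shared across that side.

\begin{fact}\label{fact: corner}
Suppose that $p$ knows $v$, and that there are two adjacent sides of $p$ across neither of which $v$ is shared. Then $D_v$ is a box, $p$ is one of its corner sites, and $v$ is shared across the two other sides.
\end{fact}

Indeed, the two neighbors of $p$ in question have a common point. They cannot lie in the same hole, since that hole would then contain $p$. By (d), they cannot lie in two different holes, nor can one lie in a hole and the other outside $D_v$. So both lie outside $D_v$.

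Fact~\ref{fact: corner} shows that each variable known at $p$ can be read directly on some side: on the west or south side, or else on the east side if $p$ is the south-west corner of its box. So a tile is determined by its four colors.

Since colors record positions, a flat of $\tau_k(\Lambda)$ projects to $\T$, with columns going to columns and rows to rows. The projection is a local isometry away from the mirrors, and it folds along each mirror. We say that tiles and mirrors lie \emph{over} their images. Two tiles facing each other across a mirror lie over the same site $p$, and they are distinct. So they differ on some variable, which is known at $p$ and is not shared across the side lying under the mirror.

\subsection{Simulating the next level}\label{sec: simulation}

We first describe a layout $\Lambda_0$ without holes. Let $d=2(K+1)$, so that the colors of $\tau_{k+1}$ are the elements of $A_k^d$. By Lemma~\ref{lm: doubling}, $\tau_{k+1}$ is defined by Equations~\eqref{eq: tau} for the doubled circuits, evaluated in $A_k$.

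For $1\le r\le d$, we have a horizontal band variable $x_r$, a vertical band variable $y_r$, and box variables $f_r$ and $g_r$. The other variables are box variables, arranged in five lists. The list $\bS$ consists of $s_1,\dots,s_d$, followed by the other variables of $\hat\phi_S$ in the order of their definition. The lists $\bN$, $\bW$ and $\bE$ are obtained in the same way from $\hat\phi_N$, $\hat\phi_W$ and $\hat\phi_E$. The list $\bC$ consists of the non-input variables of $\hat\psi$, in order.

Each domain contains $[-\frac14,\frac14]^2$. The sides of the domains are placed at pairwise distinct distances from the center, lying strictly between $\frac14$ and $\frac12$. They come in the following order, from the outermost to the innermost:
$$\begin{array}{ll}
\text{south sides:}& \bS,\ f,\ x,\ \bW,\ \bE,\ g,\ \bN,\ \bC\\
\text{north sides:}& \bN,\ f,\ x,\ \bW,\ \bE,\ g,\ \bS,\ \bC\\
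\text{west sides:}& \bW,\ g,\ y,\ \bS,\ \bN,\ f,\ \bE,\ \bC\\
\text{east sides:}& \bE,\ g,\ y,\ \bS,\ \bN,\ f,\ \bW,\ \bC.
\end{array}$$
Here $f$ stands for the list $f_1,\dots,f_d$, and similarly for $g$, $x$ and $y$. Note that the $y_r$ have no south or north side, and the $x_r$ have no west or east side.

The variable $x_r$ is twisted by $f_r$ along a vertical segment, and $y_r$ is twisted by $g_r$ along a horizontal segment. The abscissas (resp. ordinates) of these segments are pairwise distinct and lie in $(\frac18,\frac14)$. Condition (b) holds because $f$ precedes $x$ in the first two orders, and $g$ precedes $y$ in the last two.

Each non-input variable of a circuit carries its defining equation at its four corners. The other corner relations are as follows, where $\hat\phi_{S,r}$ denotes the $r$-th output variable of $\hat\phi_S$, etc.
$$\begin{array}{ll@{\qquad\quad}ll}
\text{south corners}&\text{north corners}&\text{west corners}&\text{east corners}\\[2pt]
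f_r=\hat\phi_{S,r}& f_r=\hat\phi_{N,r}& g_r=\hat\phi_{W,r}& g_r=\hat\phi_{E,r}\\
s_r=y_r& s_r=y_r-g_r& w_r=x_r& w_r=x_r-f_r\\
n_r=y_r+g_r& n_r=y_r& e_r=x_r+f_r& e_r=x_r .
\end{array}$$
One reads from the four orders that, at each corner, the variables on the right-hand side extend further out in both directions. So Condition (c) holds.

Finally, we place the following checks at distinct points of $Z=(-\frac18,\frac18)^2$: the defining equations of the five circuits; the equations
$$w_r=x_r,\quad s_r=y_r,\quad e_r=w_r+f_r,\quad n_r=s_r+g_r;$$
the four equations for $f_r$ and $g_r$ in the table above; and the equations stating that each output of $\hat\psi$ is 0. The solutions of this system of checks correspond bijectively to the tiles $(w,e,s,n)$ of $\tau_{k+1}$.

\begin{prop}\label{prop: simulation}
Let $N$ be fine for $\Lambda_0$.
\begin{itemize}
\item[(1)] One can associate with each tile of $\tau_{k+1}$ a tiled $N\times N$ block of $\tau_k(\Lambda_0)$, in such a way that matching tiles give matching blocks.
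\item[(2)] If $\tau_k(\Lambda_0)$ has a flat, then so does $\tau_{k+1}$. If it has a periodic flat with horizontal period $p$, then $\tau_{k+1}$ has a periodic flat with a horizontal period less than $p$.
\end{itemize}
\end{prop}

\begin{proof}
(1) Let $t$ be a tile of $\tau_{k+1}$. In the fundamental square, we give each box variable its value in the solution corresponding to $t$. We give $x_r$ the value $w_r$ to the west of its twist and the value $e_r$ to the east. We give $y_r$ the value $s_r$ to the south of its twist and the value $n_r$ to the north. All the relations hold. Only band variables are shared across the boundary of the square, so each side of the block depends only on the corresponding color of $t$.

(2) Consider a flat of $\tau_k(\Lambda_0)$. As there are no holes, an eastern mirror must lie over the east side of a domain, and hence over an abscissa in $(\frac14,\frac12)$. Likewise, a western mirror lies over an abscissa in $(-\frac12,-\frac14)$.

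Call \emph{passage} a maximal set of consecutive columns lying over $[-\frac14,\frac14]$. A passage contains no mirror, so it covers this interval and has a well-defined sign. When we leave a passage by its east end, there are two possibilities. Either we meet an eastern mirror, turn back, and enter a passage by its east end. Or we cross the abscissa $\frac12$ and enter a passage by its west end. In neither case can we meet any other mirror on the way. The west end is symmetric. So the passages are indexed by $\Z$, and two consecutive passages are separated by one mirror if their signs differ, and by none otherwise. The same holds for passages of rows.

The intersection of a passage of columns and a passage of rows contains one copy of $Z$. There, every variable is known and has a constant value, and all the checks hold. This defines a tile of $\tau_{k+1}$. We claim that these tiles, with the signs of the passages, form a flat.

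Let $t$ and $t'$ be horizontally adjacent, and follow a row which crosses both copies of $Z$. The variable $x_r$ is known along the whole row and changes only at its twist. So it carries the color of $t$ to the facing side of $t'$, and the two colors match. Now suppose that the two passages are separated by a mirror. A variable known next to the mirror is known all the way to $Z$, on either side. The two tiles of our row which touch the mirror are therefore determined by $t$ and by $t'$, in the same manner. Since they are distinct, we have $t\ne t'$. Vertical adjacency is treated in the same way.

Finally, if the given flat is periodic, then so is the new one. The number of passages in $p$ consecutive columns of a period is a horizontal period of the new flat, and it is less than $p$.
\end{proof}

\subsection{Rooms}\label{sec: rooms}

The load of $\Lambda_0$ is larger than $K$, and we will lower it by adding holes. This has to be done with care.

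\begin{remark}
Suppose that a horizontal corridor in which $u$ is known crosses a vertical corridor in which $v$ is known, and that no relation is placed in the crossing. We can then reflect the crossing in its four sides, changing the value of $u$ at each horizontal mirror and that of $v$ at each vertical mirror. The result is a periodic flat. We must therefore avoid small rectangles whose four sides all run along holes.
\end{remark}

We use the following pattern. The \emph{rooms} are the translates under $4\Z^2$ of the rectangles
$$[-1,1]\times[-2,2],\qquad [1,3]\times[-1,1],\qquad [1,2]\times[1,3],\qquad [2,3]\times[1,3].$$
The \emph{cells} are the translates of $[0,4]^2$ under $4\Z^2$, and the lines containing their sides are the \emph{cell lines}; see Figure~\ref{fig: rooms}. The rooms cover the plane and have disjoint interiors. Each room meets at most 8 others, and each point lies in at most 4 rooms. No side of a room lies on a cell line, no room meets two opposite sides of a cell, and no room contains a whole side of a cell.

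\begin{figure}[htbp]
\centering
\setlength{\unitlength}{9mm}
\begin{picture}(4,4)
\put(0,0){\dashbox{0.1}(4,4){}}
\thicklines
\put(1,0){\line(0,1){4}}
\put(3,0){\line(0,1){4}}
\put(0,2){\line(1,0){1}}
\put(3,2){\line(1,0){1}}
\put(1,1){\line(1,0){2}}
\put(1,3){\line(1,0){2}}
\put(2,1){\line(0,1){2}}
\end{picture}
\caption{\small A cell (dashed) and the eight rooms which meet it.}\label{fig: rooms}
\end{figure}

Let $B$ be a rectangle with non-empty interior, contained in a cell. We say that $B$ is \emph{enclosed} if each side of $B$ either lies on the boundary of the cell, or is contained in the facing side of a single room. That is, the south side of $B$ must be contained in the north side of a room, and so on.

\begin{lemma}\label{lm: rooms}
The only enclosed rectangle in a cell is the cell itself.
\end{lemma}

\begin{proof}
Let $B=I\times J\subseteq[0,4]^2$ be enclosed. Its coordinates are integers. Up to the symmetry $x\mapsto4-x$, there are four cases.

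If $I\supseteq[0,2]$, then no horizontal side of a room contains a horizontal side of $B$, so $J=[0,4]$. No vertical side of a room then contains a vertical side of $B$, so $I=[0,4]$.

If $I=[0,1]$, then the endpoints of $J$ lie in $\{0,2,4\}$. But the east side of $B$ forces $J$ to be contained in $[0,1]$, $[1,3]$ or $[3,4]$, a contradiction.

If $I=[1,3]$, then the south side of $B$ is at height 0 or 1 and the north side at height 3 or 4. But the west side forces $J\subseteq[0,2]$ or $J\subseteq[2,4]$, a contradiction.

If $I=[1,2]$, then the west side forces $J\subseteq[0,2]$ or $J\subseteq[2,4]$, and the east side forces $J\subseteq[1,3]$. So 2 is an endpoint of $J$. But no side of a room contains $[1,2]\times\{2\}$.
\end{proof}

\subsection{Thinning}\label{sec: thinning}

We say that a variable $v$ is \emph{busy} at a point if this point lies on the boundary of $D_v$ or of a hole of $v$, or on a twist involving $v$, or if it carries a relation involving $v$.

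Starting from $\Lambda_0$, we define a sequence of layouts. Suppose that $\Lambda_j$ has been constructed and has load $m\ge24$. Choose an integer $M$ which is fine for $\Lambda_j$, and rescale the pattern of rooms so that its cells are the $M^2$ squares of side $1/M$ in $\T$. We say that $v$ is \emph{eligible} for a room $R$ if it is known somewhere in $R$ and is busy at no point of $R$. In that case, $R$ lies in the interior of $D_v$ and avoids the holes, twists and relations of $v$.

We go through the rooms in any order. For each room $R$, we choose if possible an eligible variable which has not already been chosen for a room meeting $R$, and we make $R$ a new hole of this variable. The result is a layout $\Lambda_{j+1}$.

\begin{lemma}\label{lm: load}
The load of $\Lambda_{j+1}$ is at most $m-1$.
\end{lemma}

\begin{proof}
We first show that at most 15 variables of $\Lambda_j$ are busy at any point $z$. In $\Lambda_0$, the point $z$ lies on at most one vertical side or twist, on at most one horizontal side or twist, and it carries at most one relation. This accounts for at most $2+2+3=7$ variables. The sides of the holes created at a given step are not on the cell lines of that step, whereas the sides of all earlier holes are. So the vertical sides of holes through $z$ all come from a single step, and so do the horizontal ones. Each of these two steps contributes at most 4 holes. The total is at most 15.

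The sides, twists and relations of $\Lambda_j$ consist of edges and vertices of the grid of mesh $3/M$. A room $R$ has width and height at most $1/M$, so the edges and vertices of this grid which meet $R$ have a common point. Hence at most 15 variables are busy somewhere in $R$.

If some site of $R$ knows $m$ variables, then at least $m-15\ge9$ variables are eligible for $R$. Since $R$ meets at most 8 other rooms, one of them is chosen. An eligible variable is known throughout $R$, so every site of $R$ loses a variable.
\end{proof}

The process therefore stops at a layout $\Lambda$ of load at most 23. We fix an integer $N$ which is a multiple of $12M$ for each $M$ used above. It is fine for $\Lambda$ and for all the $\Lambda_j$, and from now on we use the same sites for all these layouts. Forgetting values defines a \emph{restriction} map from $\tau_k(\Lambda_j)$ to $\tau_k(\Lambda_{j+1})$, which sends matching tiles to matching tiles.

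\begin{prop}\label{prop: thinning}
Every flat of $\tau_k(\Lambda_{j+1})$ is the restriction of a unique flat of $\tau_k(\Lambda_j)$ with the same signs. In particular, the two flats have the same periods.
\end{prop}

\begin{proof}
We use the cells and rooms of the step from $\Lambda_j$ to $\Lambda_{j+1}$. In $\Lambda_j$, all the sites of a cell know the same variables, and all the twists lie on cell lines. Consider a flat of $\tau_k(\Lambda_{j+1})$.

\medskip
\noindent\emph{Every mirror lies over a cell line.}
Cut the flat along all its mirrors, and along all the lines lying over cell lines. Each piece is a finite rectangle, which projects bijectively onto a rectangle $B$ contained in a cell. We show that $B$ is enclosed.

Consider a side of $B$ which is not on the boundary of the cell, say the south side. It lies under a southern mirror. Let $p$ be a site of $B$ along this side. The two tiles over $p$ which face each other across the mirror differ on some variable $v$, which is known at $p$ and not at the site below $p$. These two sites are in the same cell, so the lower one lies in a room $R$ which is a new hole of $v$, and $p$ touches the north side of $R$.

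Let $p'$ be a neighbor of $p$ along the south side of $B$. It is in the same cell. It is not in $R$, but it touches $R$, so it is in no other hole of $v$. Hence $p'$ knows $v$. There is no twist between $p$ and $p'$, so the two tiles over $p'$ also differ on $v$. It follows that the site below $p'$ lies in a hole of $v$. This hole meets $R$, so it is $R$. By induction, the whole south side of $B$ is contained in the north side of $R$.

The other sides are treated in the same way. So $B$ is enclosed, and by Lemma~\ref{lm: rooms} it is a full cell. This proves the claim, and it shows that the flat is a union of \emph{blocks}, each projecting bijectively onto a cell.

\medskip
\noindent\emph{Filling in the holes.}
Let $v$ be a variable known in a given cell in $\Lambda_j$. The holes of $v$ are pairwise disjoint, and none meets two opposite sides of the cell. So any path of sites in the cell can be rerouted around them, and the sites of the cell which know $v$ in $\Lambda_{j+1}$ form a connected set. This set meets each side of the cell, since covering a side requires two rooms which meet. Therefore $v$ has a single value in each block over this cell. We give $v$ this value at all the sites of the block.

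The relations still hold, since no hole of $v$ touches a relation involving $v$. So we have obtained tiles of $\tau_k(\Lambda_j)$, and they match within each block.

Now consider the common side of two blocks, whether or not it is on a mirror. Let $v$ be shared in $\Lambda_j$ across the corresponding side of a cell. Since no side of a room lies on a cell line, $v$ is still shared in $\Lambda_{j+1}$ across some part of this side. If the side lies on the twist of $v$, the twisting variable is shared there as well. So the two blocks record the same value for $v$, and the new tiles match. Finally, tiles facing each other across a mirror remain distinct, because their restrictions are distinct. We have thus constructed a flat of $\tau_k(\Lambda_j)$.

Uniqueness holds because, in any flat of $\tau_k(\Lambda_j)$ restricting to the given one, each variable is constant on each block.
\end{proof}

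\begin{cor}\label{cor: thinning}
Both statements of Proposition~\ref{prop: simulation} hold for $\Lambda$ in place of $\Lambda_0$.
\end{cor}

\section{Effective construction}\label{sec: effective}

So far, we have fixed the integer $K$, then the five circuits, and then the layout $\Lambda$ and the integer $N$. None of them depends on $q$, $\theta$, $\delta$ or $k$. We can now choose the parameters.

\subsection{Programming the layout}\label{sec: programming}

\begin{prop}\label{prop: programming}
Suppose that $q$ exceeds $N^2$ and all the indices. One can compute a map $\theta$ such that, for every $\delta$ and every live $k$, the tile sets $\tau_k$ and $\tau_k(\Lambda)$ are equal up to a renaming of colors.
\end{prop}

\begin{proof}
\emph{Encoding the colors.}
In each row of sites, consider for each variable the maximal runs of consecutive sites which know it. These runs are arcs of a circle, or the whole circle, and each site lies in at most 23 of them. We can therefore give each run a \emph{slot} in $\{1,\dots,46\}$, so that runs with a common site have distinct slots. Indeed, we give private slots to the runs through one fixed site, and we use 23 more slots, greedily, for the remaining intervals. We do the same in each column. We also number the sites by distinct elements of $\Sigma$.

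We encode the color of a vertical side by a tuple $z\in A_k^{K+1}$. Here $z_0$ is the number of the site to the east of this side. For $a\ge1$, $z_a$ is the value recorded for the shared variable whose run in this row has slot $a$, and $z_a=0$ if there is no such variable. Horizontal sides are encoded in the same way, using the site to the north and the slots of the column. This encoding is injective. If $(w,e,s,n)$ encodes a tile at site $p$, then each of $w_0,e_0,s_0,n_0$ determines $p$.

In what follows, a \emph{combination} means a linear combination of monomials, whose coefficients are integers depending only on $p$.

\medskip
\noindent\emph{Claim 1. The encoded tiles at site $p$ are the common zeros of $4K+5$ combinations of monomials in $(w,e,s,n)$.}

We saw after Fact~\ref{fact: corner} that the value of each variable known at $p$ can be read directly in some coordinate, and we fix such a coordinate. Each of the $4(K+1)$ coordinates must then be equal to a prescribed constant, or to one of the chosen coordinates, or, on a twist, to the sum of two of them. This gives $4K+4$ equations. The last equation is the relation assigned to $p$, or $0=0$ if there is none.

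\medskip
\noindent\emph{Claim 2. On the encoded tiles at site $p$, each coordinate of $e-w$ is equal to a combination of monomials in $s$, and also to a combination of monomials in $n$. The same holds for $n-s$, with $w$ and $e$ in place of $s$ and $n$.}

By symmetry, it suffices to consider $e-w$. The coordinate $e_0-w_0$ is a constant. Let $a\ge1$. At most one variable $v$ known at $p$ has slot $a$ in the row of $p$. If there is none, or if $v$ is shared across neither vertical side, then $e_a-w_a=0$.

Suppose that $v$ is shared across both vertical sides. Then $e_a-w_a=0$, unless the east side lies on the twist of $v$ by some variable $f$. In that case $e_a-w_a=\alpha(f)$. The variable $f$ is a box variable shared across all four sides, so $\alpha(f)$ is a coordinate of $s$ and a coordinate of $n$.

Suppose that $v$ is shared across exactly one vertical side. Then neither vertical side lies on a twist of $v$, and $e_a-w_a=\pm\alpha(v)$. Let $\sigma$ be one of the two horizontal sides. If $v$ is shared across $\sigma$, then $\alpha(v)$ is a coordinate of the color of $\sigma$ or, on a twist, the difference of two such coordinates. If it is not, then by Fact~\ref{fact: corner}, $p$ is a corner site of $D_v$, and $\alpha(v)$ is given by the gate in the relation at $p$. By Definition~\ref{def: layout} (c) and (d), the variables of this gate are shared across $\sigma$ and are not twisted there. So their values are coordinates of the color of $\sigma$. This proves the claim.

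\medskip
\noindent\emph{Choosing $\theta$.}
The coefficients in Claims 1 and 2 are computed from the layout alone. They do not depend on $k$, on $\delta$, or on the values of $\theta$. Since all the indices are distinct, we can define $\theta$ so that, when the control is the constant string that it should be at site $p$, the programmable expressions in $\psi$ are the combinations of Claim~1, and those in $\phi_S,\phi_N,\phi_W,\phi_E$ are the combinations of Claim~2. When $s_0$ is an element of $\Sigma$ which is not the number of a site, we let the first programmable expression in $\psi$ be equal to 1. The values $\theta(2,a)$ and $\theta(3,a)$ are as in Section~\ref{sec: tau}, and all the other values are 0.

Let $k$ be live, so that $\chi=1$ and $\theta(2,c_k)=0$. By the two claims, every encoded tile satisfies \eqref{eq: tau}. Conversely, let $(w,e,s,n)\in\tau_k$. The equation $\sh(s_0,s_0)=s_0$ shows that $s_0$ is a constant string. The first programmable expression in $\psi$ then shows that $s_0$ is the number of a site $p$. By Claim~1, $(w,e,s,n)$ is an encoded tile at $p$.
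\end{proof}

\subsection{Proof of the main theorem}\label{sec: proof}

We first choose $\delta$. Given $\delta$, consider the sequences $b_k\colon\Z\to\Sigma$ defined by
$$b_0(0)=1,\qquad b_0(i)=0\ \ (i\ne0),\qquad b_{k+1}(i)=\delta(b_k(i),b_k(i+1)).$$
The support of $b_k$ lies in $[-k,0]$, and \eqref{eq: c} shows by induction that $c_k$ is the string $b_k(1-2^k)\cdots b_k(0)$.

We use the usual simulation of $\calM$ by such a one-way cellular automaton. Write each configuration of $\calM$ as a bi-infinite word, with the state attached to the scanned symbol, and let $b_k(i)$ be the pair of symbols in positions $2i+k$ and $2i+k+1$ at time $k$. Then $b_{k+1}(i)$ is a function of $b_k(i)$ and $b_k(i+1)$. We write 0 for the blank pair, 1 for the initial non-blank pair, 2 for every pair containing the accepting state, and 3 for every pair containing the rejecting state. The other pairs get distinct larger integers. We take $q$ larger than all these integers, than $N^2$ and than all the indices, and we let $\delta$ be 0 wherever it is still undefined.

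If $\calM$ does not halt, then every $k$ is live. If $\calM$ halts at time $\ell$, then every $k<\ell$ is live, and exactly one of the letters 2 and 3 occurs in $c_\ell$: the letter 2 if $\calM$ accepts, and the letter 3 if it rejects.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $\theta$ be given by Proposition~\ref{prop: programming}, and let $\tau=\tau_0$. This tile set is computable from $\calM$, and it is deterministic by Fact~\ref{fact: tau}. By Proposition~\ref{prop: programming} and Corollary~\ref{cor: thinning}, the following hold for every live $k$.
\begin{itemize}
\item[(i)] Each tile of $\tau_{k+1}$ gives a tiled $N\times N$ block of $\tau_k$, and matching tiles give matching blocks.
\item[(ii)] A flat of $\tau_k$ gives a flat of $\tau_{k+1}$, and a periodic flat gives a periodic flat with a smaller horizontal period.
\end{itemize}

Suppose that $\calM$ accepts at time $\ell$. Then $\tau_\ell$ is empty, so $\tau_0$ has no flat by (ii).

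Suppose that $\calM$ rejects at time $\ell$. Then $\tau_\ell$ contains the tile $(0,0,0,0)$, which tiles the plane periodically. By (i), $\tau_0$ has a periodic tiling.

Suppose that $\calM$ does not halt. Each $\tau_k$ is non-empty, since $\tau_k(\Lambda)$ has tiles at every site without a relation. By (i), $\tau_0$ tiles a square of side $N^k$ for every $k$, and by compactness it tiles the plane. If $\tau_0$ had a periodic flat, (ii) would produce an infinite decreasing sequence of positive integers.

In each case, the statement on $G_\tau$ follows from Lemma~\ref{lm: flats}.
\end{proof}

\section{Applications to algorithmic problems}\label{sec: applications}

We recall the automatic structure of Niblo and Reeves \cite{NR}. If $\tau$ is deterministic, the group $G_\tau$ is generated by the edges of $X_\tau$ and the diagonals of its squares, and the language $L$ of \emph{normal cube paths} defines a biautomatic structure on it. A normal cube path crosses exactly the hyperplanes which separate its endpoints. The language $L$ is defined by a condition on pairs of consecutive letters, and its fellow traveller constant does not depend on $\tau$. Since the word problem is uniformly solvable in these groups, the automata of this structure can be computed from $\tau$.

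\subsection{Recognizing hyperbolic groups}

\begin{cor}\label{cor: hyperbolicity}
There is no algorithm which, given a finite non-positively curved square complex, decides whether its fundamental group is hyperbolic, and none which decides whether this group contains $\Z^2$. Both problems are also undecidable for groups given by a finite presentation and a biautomatic structure.
\end{cor}

\begin{proof}
By Theorem~\ref{thm: main}, such algorithms would decide whether a Turing machine accepts, and whether it rejects, respectively.
\end{proof}

\subsection{Height of quasi-convex subgroups}

The \emph{height} of a subgroup $H$ is the supremum of the integers $m$ for which there are $m$ distinct cosets $u_jH$ such that $\bigcap_ju_jHu_j\inv$ is infinite. A subgroup $H$ is \emph{$L$-quasi-convex} if the $L$-representatives of its elements label paths which stay at bounded distance from $H$. Its \emph{Stallings graph} is the part of its Schreier graph traced out by these paths \cite{KMW}.

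\begin{cor}\label{cor: height}
There is no algorithm which, given a biautomatic structure with language $L$ and the Stallings graph of an $L$-quasi-convex subgroup $H$, decides whether $H$ has finite height. This remains true if $H$ is assumed to be free and its Stallings graph to have a single vertex.
\end{cor}

\begin{proof}
Let $\calM$ be a machine which never rejects, let $\tau$ be given by Theorem~\ref{thm: main}, and let $H\le G_\tau$ be generated by the horizontal colors. The corresponding bouquet of loops is locally convex in $X_\tau$, so $H$ is free and acts cocompactly on a convex tree in $\tilde X_\tau$. The normal cube paths between vertices of this tree are its geodesics. Hence $H$ is $L$-quasi-convex, and its Stallings graph is the bouquet.

If $\calM$ accepts, then $H$ is a quasi-convex subgroup of a hyperbolic group, and such subgroups have finite height \cite{GMRS}.

If $\calM$ does not halt, consider $m$ consecutive rows in a tiling. Two vertical cuts through these rows carry the same word $a_1\cdots a_m$. Let $u_j=a_1\cdots a_j$, and let $h_0,\dots,h_m\in H$ be the labels of the horizontal segments between the two cuts, from bottom to top. Then $h_0=u_jh_ju_j\inv$ for each $j$, and $h_0$ has infinite order. The cosets $u_jH$ are distinct, since the morphism $G_\tau\to\Z$ which counts vertical letters kills $H$ and maps $u_j$ to $j$. As $m$ is arbitrary, $H$ has infinite height.
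\end{proof}

\subsection{Virtual specialness}

We use two facts on the special cube complexes of Haglund and Wise \cite{HW}. If $Y$ is special, then labeling each edge by its hyperplane embeds $\pi_1(Y)$ in a right-angled Artin group \cite{HW}. Moreover, a compact non-positively curved cube complex with hyperbolic fundamental group has a finite special cover \cite{Agol}.

\begin{cor}
There is no algorithm which decides whether a finite non-positively curved square complex has a finite special cover.
\end{cor}

\begin{proof}
Let $\calM$ be a machine which never rejects. If it accepts, then $X_\tau$ has a finite special cover by \cite{Agol}.

Suppose that $\calM$ does not halt and that $Y$ is a finite special cover of $X_\tau$. Lift a tiling to $Y$. By the pigeonhole principle, the grid contains a rectangle whose four corners map to the same vertex of $Y$. Opposite sides of this rectangle cross the same sequence of hyperplanes, so they define the same element of $\pi_1(Y)$. The bottom and left sides therefore commute. Counting horizontal and vertical letters shows that they generate a copy of $\Z^2$, and this contradicts Theorem~\ref{thm: main} (3).
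\end{proof}

\end{document}
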